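\documentclass[oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumitem,natbib}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Connectivity of semi-algebraic sets via nested ridges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joining two points within a semi-algebraic set is a basic task in real algebraic geometry and motion planning. A set of degree $d$ in $\R^n$ has $d^{O(n)}$ connected components. However, the best known bounds for the degree of a connecting path, and for the cost of deciding whether one exists, have an exponent of order $n\log n$. This paper shows that an exponent of $d$ linear in $n$ suffices. Two points in the same component of a closed semi-algebraic set are joined by a path of degree $2^{O(n^2)}d^{2n-1}$, and the exponent cannot be lowered below $n-1$. The degree can also be bounded by $2^{O(n^{1+\varepsilon})}d^{O(n)}$, for each fixed $\varepsilon>0$, and by $(nd)^{O(n\log\log n)}$. A randomized algorithm counts components and answers connectivity queries within the last two bounds, for hypersurface complements and for bounded real algebraic sets with arbitrary singularities. The construction projects each point onto a sequence of nested density ridges, all given by explicit polynomial equations.
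\end{abstract}

\section{Introduction}
\label{sec:intro}

A semi-algebraic set is a subset of $\R^n$ described by finitely many polynomial inequalities. The collision-free positions of a robot form such a set, and planning a motion amounts to joining two of its points \citep{SchwartzSharir1983}. For a real algebraic set of degree $d$, the number of connected components is $d^{O(n)}$, and a point in each can be found in $d^{O(n)}$ operations \citep{BPR2006}. It is a long-standing question whether connectivity also admits an exponent linear in $n$; see \cite{BasuRoy2014} and the survey by \cite{Basu2017}. The question has a geometric form, on the degree of a connecting path, and an algorithmic form, on the cost of counting components and answering connectivity queries.

Earlier work follows two lines. The first builds \emph{roadmaps}, semi-algebraic curves that meet each component in a nonempty connected set. They were introduced by \cite{Canny1988}, and \cite{BPR2000} computed them deterministically in $d^{O(n^2)}$ operations. \cite{SS2011} and \cite{BRSS2014} lowered the exponent to $O(n^{3/2})$. For arbitrary algebraic sets, \cite{BasuRoy2014} obtained connecting paths of complexity $(n^{\log n}d)^{O(n\log n)}$, computable in $(n^{\log n}d)^{O(n\log^2n)}$ operations. For smooth bounded sets, \cite{SS2017} gave a randomized algorithm with output degree and cost $(nd)^{O(n\log n)}$. \cite{Prebet2024} extended the underlying connectivity result to unbounded smooth sets. To our knowledge, these are the best available bounds. The second line uses gradient trajectories. \cite{DK2006} compared them with ridge and valley lines and bounded the \emph{length} of connecting paths in the unit ball by $O(d)^{n-1}$. \cite{Hong2020} decided connectivity by following them between critical points. These trajectories are in general transcendental, so they give no bound on degrees.

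The approach of this article resembles a scheme in dimension reduction. \cite{GP2022} describe the ridge of a bivariate density through an implicit equation, project each point onto it, and then measure the displacement along it to the center. For higher dimensions they point to iterated projections on nested spaces. We study connectivity, which they do not consider. We put a density on the set and take its ridge. We then put a new density on the ridge and take the ridge of that one, until a finite set remains. A generic point reaches this finite set by one projection per ridge, so the costs of the projections add up. None of the results of that paper is needed.

Several ingredients have close precedents. Our ridges are taken in fixed coordinate directions, which makes them relative polar varieties, and polar varieties of polar varieties are used by \cite{BasuRoy2014} and \cite{SS2017}. The growth of degrees under iterated Jacobians is the one in \cite{Khovanskii1991}. Coverings by families of connecting paths appear in \cite{BPR2008}. Linking the critical points of a barrier function is the method of \cite{Hong2020}. What is new is the use of a long sequence of ridges at each level of a recursion, with only one multiplicative cost per level.

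There are three contributions. First, we bound the degree of connecting paths by $2^{O(n^2)}d^{2n-1}$. This settles the geometric question in each fixed dimension, with an exponent that is optimal up to a factor of about two. Second, we reduce the depth of the recursion from $\log n$ to $\log\log n$, which gives the bound $(nd)^{O(n\log\log n)}$ uniformly in $n$ and $d$. Third, we turn the construction into a randomized algorithm that attains both the linear exponent and the uniform bound. We do not obtain $d^{O(n)}$ without an additional factor when $d$ is bounded and $n$ grows.

Section \ref{sec:ridges} defines nested ridges and gives their basic properties. Section \ref{sec:paths} constructs the paths and states Theorem \ref{thm:paths}. Section \ref{sec:algo} contains the algorithm, Theorem \ref{thm:algo}, and some examples. Section \ref{sec:discussion} discusses limitations. All proofs are in Appendix \ref{app}.

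\section{Nested ridges}
\label{sec:ridges}

\subsection{Definition}

We need a class of sets that is stable under taking both ridges and fibers.

\begin{definition}[Chart]
Let $0\le m\le n$, $c=n-m$, and $F_1,\ldots,F_c,g\in\R[x_1,\ldots,x_n]$. Put $\Delta:=\det(\partial F_i/\partial x_{m+k})_{i,k\le c}$, with $\Delta=1$ if $c=0$. If $\Delta$ divides $g$, the set
\[
X:=\{x\in\R^n:F_1(x)=\cdots=F_c(x)=0,\ g(x)\ne0\},
\]
together with these polynomials, is a \emph{chart}. It has \emph{type} $(m,\delta,e)$, with $\delta,e\ge1$, if $\deg g\le e$ and $\deg F_i\le d_i$ for positive integers $d_i$ such that $\prod_id_i\le\delta$ and $\sum_id_i\le e$.
\end{definition}

A chart is an analytic manifold on which the \emph{base coordinates} $x_1,\ldots,x_m$ are local coordinates at every point. We write $\partial_1,\ldots,\partial_m$ for the corresponding derivatives along $X$. For $b\in\R^{m-j}$, the \emph{fiber} $X_b$ is obtained by fixing $(x_1,\ldots,x_{m-j})=b$. It is a chart of type $(j,\delta,e)$.

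Let $\overline X$ be the Zariski closure of the complex solutions of $F=0$, $g\ne0$. It is empty or has pure dimension $m$. By the B\'ezout inequality \citep{Heintz1983}, its degree is at most $\delta$. Here the degree of an algebraic set is the sum of the degrees of its irreducible components. In particular, a chart with $m=0$ has at most $\delta$ points.

\begin{definition}[Ridge of a chart]
\label{def:ridge}
Let $1\le j\le m$ and $I=\{m-j+1,\ldots,m\}$. For $u\in\R^n$ with $u_i=0$ if $i\notin I$, put
\begin{equation}
h(x):=g(x)^{-2}+\|x-u\|^2,\qquad x\in X.\label{eq:h}
\end{equation}
The \emph{ridge of codimension $j$} of the unnormalized density $\exp(-h)$ is
\[
\mathcal R_j(X,u):=\big\{x\in X:\partial_ih(x)=0\text{ for }i\in I,\ \det\big(\partial_i\partial_kh(x)\big)_{i,k\in I}\ne0\big\}.
\]
\end{definition}

The density is a Gaussian centered at $u$ and damped at the boundary of $X$. The sublevel sets of $h$ are compact. Two things differ from the usual density ridge. The transversal directions are coordinate directions instead of Hessian eigenvectors, and the transversal Hessian is only required to be invertible.

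\subsection{Some useful properties}

The first property allows the construction to be iterated.

\begin{proposition}[Implicit equations]
\label{prp:chart}
If $X$ has type $(m,\delta,e)$, then $\mathcal R_j(X,u)$ is a chart of type $(m-j,\,\delta(5e)^j,\,7je)$.
\end{proposition}

The second property says that a generic point can be projected onto the ridge without leaving its component in the fiber.

\begin{proposition}[Ridges meet generic fibers]
\label{prp:generic}
Let $X$ have type $(m,\delta,e)$. There is a nonzero polynomial $H(b,u)$, of degree at most $10je\delta(5e)^m$, with the following property. If $H(b,u)\ne0$, then every critical point of $h$ on $X_b$ belongs to $\mathcal R_j(X,u)$, and every connected component of $X_b$ contains such a point.
\end{proposition}

\begin{definition}[Tower of ridges]
A \emph{tower} over $X$ with block size $j$ is a sequence $X=X_0\supset X_1\supset\cdots\supset X_r$, with $r=\lceil m/j\rceil$, in which $X_{i+1}=\mathcal R_{j_i}(X_i,u^{(i)})$ and $j_i=\min\{j,m-ij\}$. Each $u^{(i)}$ is chosen so that $H_i(\cdot,u^{(i)})\not\equiv0$, where $H_i$ is the polynomial of Proposition \ref{prp:generic} for $X_i$.
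\end{definition}

The last set $X_r$ is finite. By Proposition \ref{prp:chart}, all the charts in the tower and all their fibers admit the parameters
\begin{equation}
e'=(7j)^re,\qquad \delta'=\delta(5e')^m.\label{eq:tower}
\end{equation}
The exponent in $\delta'$ is the dimension $m$ of the chart and not the ambient dimension $n$. Therefore, charts of small dimension can afford long towers.

\section{Connecting paths}
\label{sec:paths}

\subsection{Degree distance}

The \emph{degree} of a nonconstant semi-algebraic path is that of the Zariski closure of its image. It is convenient to regard it as a distance.

\begin{definition}[Degree distance]
Let $K\subset\R^n$ be compact and let $p,q\in K$ be distinct. Then $\dist_K(p,q)$ is the least degree of an algebraic curve $C\subset\mathbb C^n$ such that $p$ and $q$ lie in the same connected component of $C\cap K$, or $\infty$ if there is none. We put $\dist_K(p,p)=0$ and denote the associated diameter by $\diam_K$.
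\end{definition}

Taking unions of curves gives the triangle inequality. The next result lets us disregard nongeneric points altogether.

\begin{proposition}[Limits and coverings]
\label{prp:cover}
\leavevmode
\begin{enumerate}[label=(\textit{\roman*})]
\item Let $K_1\supset K_2\supset\cdots$ be compact sets with intersection $K$. If $p_\nu\to p$, $q_\nu\to q$, and $\dist_{K_\nu}(p_\nu,q_\nu)\le a$, then $\dist_K(p,q)\le a$.
\item Let $Y\subset K$ be connected and let $Z\subset K$ be finite. If every point of a dense subset of $Y$ is within distance $a$ of $Z$, then $\diam_KY\le2a|Z|$.
\end{enumerate}
\end{proposition}

\subsection{Projections along a tower}

We say that a chart $X$ \emph{fills} a connected set $Y$ if some union of connected components of $X$ is a dense subset of $Y$. In particular, $X$ fills each of its components.

\begin{proposition}[Tower bound]
\label{prp:tower}
Let $X$ fill a connected subset $Y$ of a compact set $K$, and let $X_0\supset\cdots\supset X_r$ be a tower over $X$. Suppose that $\diam_KY'\le a_i$ whenever $Y'\subset K$ is a connected component of a $j_i$-dimensional fiber of $X_i$. Then
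\[
\diam_KY\le2\,|X_r|\,(a_0+\cdots+a_{r-1}).
\]
\end{proposition}

With block size one the fibers are curves, and no recursion is needed. The price is that \eqref{eq:tower} then contains a factor $2^{O(n^2)}$. Larger blocks reduce this factor, but their fibers must be treated recursively.

\subsection{Choice of the block sizes}

Let $n\ge2$ and fix a parameter $\kappa\in[2,n]$. At depth $l$ of the recursion the charts have dimension at most $m_l$ and the block size is $m_{l+1}$, where
\begin{equation}
m_0=n,\qquad m_{l+1}=\max\bigg\{1,\bigg\lfloor\frac{m_l}{\kappa}\sqrt{\frac{m_l}{n}}\bigg\rfloor\bigg\},\qquad r_l=\lceil m_l/m_{l+1}\rceil.\label{eq:blocks}
\end{equation}
Let $L$ be the first index with $m_L=1$. Starting from $e_0=d$ and $\delta_0=1$, put
\begin{equation}
e_{l+1}=(7n)^{r_l+1}e_l,\qquad\delta_{l+1}=\delta_l(5e_{l+1})^{m_l}.\label{eq:sizes}
\end{equation}
These numbers dominate \eqref{eq:tower}. The spare factor $7n$ is used in Section \ref{sec:algo}.

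\begin{proposition}[Depth and sizes]
\label{prp:blocks}
We have $L\le2+\log_{3/2}(\log n/\log\kappa)$, $\sum_{l<L}(r_l+1)\le11\kappa\sqrt n$, and
\[
e_L\le\delta_L\le D:=(5d)^{2n}(7n)^{38\kappa n}.
\]
\end{proposition}

\subsection{Degree of connecting paths}

For $n,d\ge2$ define
\[
B(n,d):=\min_{2\le\kappa\le n}(n^\kappa d)^{\,n\,(1+\log(\log n/\log\kappa))}.
\]
The choices $\kappa=2$ and $\kappa=\max\{2,n^{\varepsilon/2}\}$ give, for $n\ge3$ and each fixed $\varepsilon\in(0,1]$,
\begin{equation}
B(n,d)\le(nd)^{O(n\log\log n)}\qquad\text{and}\qquad B(n,d)\le2^{O(n^{1+\varepsilon})}d^{O(n)}.\label{eq:B}
\end{equation}
The constants in the second bound depend on $\varepsilon$. All other implied constants are absolute.

\begin{theorem}[Connecting paths]
\label{thm:paths}
Let $n,d\ge2$. Let $S\subset\R^n$ be obtained by finite unions and intersections from sets $\{Q_i\ge0\}$, where the $Q_i$ are real polynomials with $\sum_i\deg Q_i\le d$. Any two distinct points in the same connected component of $S$ are joined in $S$ by a semi-algebraic path of degree at most
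\[
\min\Big\{4\cdot5^{2n-1}\,7^{(n-1)^2}(d+2)^{2n-1},\ B(n,d)^{O(1)}\Big\}.
\]
\end{theorem}

\begin{remark}
No smoothness or boundedness is assumed. Algebraic sets are covered because $\{P=0\}=\{-P^2\ge0\}$. The theorem also holds if all the inequalities are strict, since a path in such a set lies in the set defined by the inequalities $Q_i-\eta\ge0$ for some $\eta>0$.
\end{remark}

\section{Deciding connectivity}
\label{sec:algo}

\subsection{Lifted charts}

Proposition \ref{prp:cover} does not locate the points at which the sets of the covering overlap. To obtain an algorithm, we arrange that $h$ never increases along the paths and then use Morse theory.

Let $X$ have type $(m,\delta,e)$, and let $h$ be as in \eqref{eq:h} with $j=m$. Add a first coordinate $t$ and the equation
\begin{equation}
g(x)^2\big(t-\|x-u\|^2\big)-1=0.\label{eq:lift}
\end{equation}
Together with $F=0$, it defines the graph of $h$ over $X$, which we identify with $X$. On this graph, the Jacobian $\Delta^*$ of these equations in $x_m,\ldots,x_n$ equals $\pm\Delta g^2\partial_mh$. Imposing $g\Delta^*\ne0$ gives the \emph{lifted chart} $X^*$. It has base coordinates $(t,x_1,\ldots,x_{m-1})$ and type $(m,5e\delta,7e)$.

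We build a tower over $X^*$, shortening it so that it ends at a curve $\Gamma$ with base coordinate $t$. Projections along this tower keep $h$ constant, and moving along $\Gamma$ lowers it. The lift and the tower add $m$ equations in at most $\lceil m/j\rceil+1$ steps, so \eqref{eq:sizes} still applies.

\subsection{Complete procedure}

\begin{algo}[Descent through nested ridges]
\label{alg}
The input is a depth $l$, a chart $X$ of dimension $1\le m\le m_l$, a vector $u$, and a point $p\in X$. The output is a critical point of $h$ that is joined to $p$ within $\{h\le h(p)\}$.
\begin{enumerate}[label=(\textit{\roman*})]
\item Ridge computation.
\begin{enumerate}
\item Form $X^*=X_0\supset\cdots\supset X_r=\Gamma$ with block size $m_{l+1}$ and random integer centers $u^{(i)}$. If $m=1$, then $r=0$.
\item Compute a finite set $\Theta\subset\R$ such that, over each interval of $\R\setminus\Theta$, the real points of $\overline\Gamma$ form disjoint continuous graphs.
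\end{enumerate}
\item Descent. While $p$ is not a critical point of $h$:
\begin{enumerate}
\item Move $p$ to a nearby point of $X^*$ with smaller $h$ and random rational base coordinates.
\item For $i=0,\ldots,r-1$, replace $p$ by the output of the algorithm at depth $l+1$, applied to the $j_i$-dimensional fiber of $X_i$ through $p$, with center $u^{(i)}$.
\item Follow the graph through $p$, with $t$ decreasing, until the next value in $\Theta$. Replace $p$ by the limit point.
\end{enumerate}
\item Return $p$.
\end{enumerate}
\end{algo}

To find the components of $X=\{g\ne0\}$, choose $u$ at random and compute all the critical points of $h$. From each one that is not a local minimum, take a small step in both senses of a direction of negative curvature, run Algorithm \ref{alg}, and link the point to the two outputs. The components of the resulting graph correspond to those of $X$. A query point is located by one further run.

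\begin{theorem}[Cost of connectivity]
\label{thm:algo}
Let $n,d\ge2$, and let $P\in\mathbb Z[x_1,\ldots,x_n]$ have degree at most $d$ and coefficients of at most $\tau$ bits. Let $S=\{P\ne0\}$, or let $S=\{P=0\}$ and assume that this set is bounded. There is a randomized algorithm that counts the connected components of $S$, with error probability at most $1/3$, in
\[
\tau^{O(1)}B(n,d)^{O(1)}
\]
bit operations. Within the same bounds it decides whether two points of $S$, given by real univariate representations of total size at most $\tau$, lie in the same component.
\end{theorem}

\subsection{Illustrative examples}

The first example gives the lower bound. Let $d=2k$ and $P=\sum_{i<n}(x_{i+1}-x_i^k)^2$. The set $\{-P\ge0\}$ is the irreducible curve $s\mapsto(s,s^k,\ldots,s^{k^{n-1}})$. Every nonconstant path in it has degree $(d/2)^{n-1}$. Hence, in fixed dimension, the optimal exponent of $d$ in Theorem \ref{thm:paths} lies between $n-1$ and $2n-1$.

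The second example shows the effect of \eqref{eq:blocks}. For $n=2^{20}$ and $\kappa=2$, the values of $\log_2(n/m_l)$ are approximately $0$, $1$, $2.5$, $4.8$, $8.1$, $13.2$, and $20$. The recursion has six levels, whereas halving the dimension takes twenty.

The third example is toroidal. The positions of an arm with $k$ revolute joints form a torus, which embeds in $\R^{2k}$ through the sines and cosines of the angles. Suppose that the admissible positions are described by weak trigonometric polynomial inequalities whose degrees sum to $d$. For fixed $k$, Theorem \ref{thm:paths} shows that two positions joined by some admissible motion are joined by one of degree at most a constant times $d^{4k-1}$.

\section{Discussion and conclusions}
\label{sec:discussion}

We have shown that the exponent of $d$ in the connectivity problem can be taken linear in $n$, both for the degree of paths and for the cost of randomized algorithms. Two facts are responsible. The costs of successive projections onto nested ridges add up, and the growth of degrees along a tower is paid only in the dimensions that remain.

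The strongest form of the problem asks for $d^{O(n)}$ with no further factor. By \eqref{eq:B}, our results give this when $d\ge2^{n^\varepsilon}$ for a fixed $\varepsilon>0$. For bounded $d$ they give only $n^{O(n\log\log n)}$. The obstacle is the factor $|X_r|$ in Proposition \ref{prp:tower}, which is paid in full at each depth.

There are other limitations. The algorithm is randomized, it is analyzed in the bit model rather than the arithmetic model of the works cited, and it has not been implemented. Theorem \ref{thm:paths} measures a family of inequalities by the sum of their degrees. For very many inequalities of low degree, the bound of \cite{BPR2000} has a better dependence on their number. Finally, the exact exponent between $n-1$ and $2n-1$ remains to be found.

\appendix

\section{Proofs}
\label{app}

\begin{proof}[Proof of Proposition \ref{prp:chart}]
By Cramer's rule, $\mathrm D_i:=\Delta\partial_i$ is the restriction to $X$ of a polynomial vector field. Its nonzero coefficients are, up to sign, maximal minors of the Jacobian matrix of $F$, so they have degree at most $e$. For $i\in I$, the polynomial
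\[
G_i:=g^3\sum_{k=1}^n(x_k-u_k)\,\mathrm D_ix_k-\mathrm D_ig
\]
has degree at most $4e+1\le5e$ and equals $\frac12\Delta g^3\partial_ih$ on $X$.

Let $\Delta'$ be the Jacobian of $(F,G)$ in the last $c+j$ variables. At a point of $X$ where $G=0$, the Schur complement formula gives
\[
\Delta'=\pm\Delta\det(\partial_kG_i)_{i,k\in I}=\pm\Delta\,(\Delta g^3/2)^j\det(\partial_i\partial_kh)_{i,k\in I}.
\]
Thus $\mathcal R_j(X,u)=\{F=0,\ G=0,\ g\Delta'\ne0\}$, which is a chart. The degree bounds of its equations have product at most $\delta(5e)^j$ and sum at most $(5j+1)e$. Moreover, $\deg(g\Delta')\le(5j+2)e\le7je$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:generic}]
Let $h_0=g^{-2}+\sum_kx_k^2$. On the complex solutions of $F=0$, $g\ne0$, consider the map
\[
\Psi=\big(x_1,\ldots,x_{m-j},(\partial_ih_0/2)_{i\in I}\big)
\]
to $\mathbb C^m$. Identifying $u$ with $(u_i)_{i\in I}$, the critical points of $h$ on $X_b$ are the real points of $\Psi^{-1}(b,u)$. The Jacobian of $\Psi$ is $2^{-j}\det(\partial_i\partial_kh)_{i,k\in I}$. So all these points lie on the ridge if $(b,u)$ is a regular value of $\Psi$.

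The components of $\Psi$ have common denominator $\Delta g^3$ and numerators of degree at most $5e$. By the quotient rule, the entries $\partial_i\partial_kh_0$ have a common denominator and numerators of degree at most $10e$. By the B\'ezout inequality, the closure of the critical locus of $\Psi$ has degree at most $10je\delta$. By Sard's theorem, the closure of its image has dimension less than $m$. Pulling back generic linear sections shows that this closure has degree at most $10je\delta(5e)^m$. It therefore lies in a hypersurface $\{H=0\}$ of at most that degree.

Finally, each component of $X_b$ is closed in $X$, and $h$ has compact sublevel sets. Hence $h$ attains a minimum on that component.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:cover}]
For (\textit{i}), we may assume that $p\ne q$. Take curves $C_\nu$ of degree at most $a$ and compact connected sets $A_\nu\subset C_\nu\cap K_\nu$ that contain $p_\nu$ and $q_\nu$. Effective one-dimensional cycles of a given degree in $\mathbb{CP}^n$ form a projective variety, and the relation ``the point lies on the cycle'' is closed \citep[Chapter 4]{GKZ1994}. Along a subsequence, the projective closures of the $C_\nu$ thus converge to a cycle of degree at most $a$, and the $A_\nu$ converge in the Hausdorff metric to a set $A$. This set is connected, contains $p$ and $q$, and lies in $K$ and in the affine part of the support of the limit cycle.

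For (\textit{ii}), put $U_z=\{y\in Y:\dist_K(y,z)\le a\}$ for $z\in Z$. By (\textit{i}), these finitely many sets are closed in $Y$. Their union is dense, so it is $Y$. Since $Y$ is connected, any $p,q\in Y$ admit distinct $z_1,\ldots,z_k$ with $p\in U_{z_1}$, $q\in U_{z_k}$, and $U_{z_i}\cap U_{z_{i+1}}\ne\emptyset$. The triangle inequality gives $\dist_K(p,q)\le2ak$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:tower}]
Let $Y_0$ be a union of components of $X$ that is dense in $Y$. For $p\in Y_0$, let $b_i(p)$ consist of the first $m-j_0-\cdots-j_i$ coordinates of $p$. The base coordinates are local coordinates on $X$. Therefore, the points with $H_i(b_i(p),u^{(i)})\ne0$ for all $i$ are dense in $Y_0$. Let $p_0=p$ be such a point.

Suppose that $p_i\in X_i\cap Y_0$ has been found with $b_i(p_i)=b_i(p)$. Its component in the fiber of $X_i$ over $b_i(p)$ is a connected subset of $X$, so it lies in $Y_0\subset K$. By Proposition \ref{prp:generic}, this component contains a point $p_{i+1}\in X_{i+1}$. Then $\dist_K(p_i,p_{i+1})\le a_i$, and the coordinates in $b_i(p)$ are unchanged, so the induction continues.

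Thus $p$ is within distance $\sum_ia_i$ of $X_r\cap Y_0$. Proposition \ref{prp:cover}(\textit{ii}) concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:blocks}]
Put $\rho_l=m_l/n$. For $l<L$ we have $m_l\ge2$, and hence $\rho_{l+1}\le\rho_l/2$. If also $l+1<L$, then $\rho_{l+1}\le\rho_l^{3/2}/\kappa$. Consequently,
\[
1/n<\rho_l\le\kappa^{-(3/2)^{l-1}},\qquad1\le l<L,
\]
which gives the bound on $L$.

Since $\max\{1,\lfloor y\rfloor\}\ge y/2$, we have $r_l+1\le2\kappa\rho_l^{-1/2}+2\le3\kappa\rho_l^{-1/2}$. Using $\sum_{i\ge0}2^{-i/2}<3.42$, we obtain
\[
\sum_{i\le l}(r_i+1)\le11\kappa\rho_l^{-1/2}\le11\kappa\sqrt n.
\]
Therefore $e_{l+1}\le d\,(7n)^{11\kappa\rho_l^{-1/2}}$. Finally, $\sum_lm_l\le2n$ and $\sum_lm_l\rho_l^{-1/2}=n\sum_l\rho_l^{1/2}\le3.42n$, so
\[
e_L\le\delta_L=\prod_{l<L}(5e_{l+1})^{m_l}\le(5d)^{2n}(7n)^{38\kappa n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
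We first treat a chart $X=\{g\ne0\}\subset\R^n$ of type $(n,1,d)$ that fills a connected subset $Y$ of a compact set $K$.

Take a tower with block size one. By Proposition \ref{prp:chart}, $X_i$ has type $(n-i,\gamma_i,7^id)$ with $\gamma_i=(5d)^i7^{i(i-1)/2}$. Its one-dimensional fibers lie on curves of degree at most $\gamma_i$. Proposition \ref{prp:tower} gives
\begin{equation}
\diam_KY\le2\gamma_n\sum_{i<n}\gamma_i\le4\gamma_n\gamma_{n-1}=4\cdot5^{2n-1}7^{(n-1)^2}d^{2n-1}.\label{eq:first}
\end{equation}

For the second bound, let $T(m,\delta,e)$ be the supremum of $\diam_{K'}Y'$ over all ambient spaces, compact sets $K'$, and connected sets $Y'\subset K'$ filled by a chart of type $(m',\delta,e)$ with $m'\le m$. Then $T(1,\delta,e)\le\delta$. Proposition \ref{prp:tower}, \eqref{eq:tower}, and \eqref{eq:sizes} give
\[
T(m_l,\delta_l,e_l)\le2r_l\,\delta_{l+1}\,T(m_{l+1},\delta_{l+1},e_{l+1}).
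\]
By Proposition \ref{prp:blocks}, with the value of $\kappa$ that attains $B(n,d)$,
\begin{equation}
\diam_KY\le(2nD)^LD\le B(n,d)^{O(1)}.\label{eq:second}
\end{equation}

Now let $p$ and $q$ lie in the same component of $S$. We may assume that the $Q_i$ are nonconstant. Join $p$ and $q$ by a continuous path $A\subset S$, and choose $R$ so that $Q_0:=R^2-\|x\|^2$ is nonnegative on $A$. Let $K=S\cap\{Q_0\ge0\}$. For $\eta>0$, define $K_\eta$ and $O_\eta$ by replacing each inequality $Q_i\ge0$ in the description of $K$ by $Q_i+\eta\ge0$ and by $Q_i+\eta>0$, respectively. Then $K\subset O_\eta\subset K_\eta$, and the compact sets $K_\eta$ decrease to $K$ as $\eta\downarrow0$.

Let $Y$ be the component of the open set $O_\eta$ that contains $A$, and let $g=\prod_{i\ge0}(Q_i+\eta)$. The factors of $g$ have constant signs on each component of $\{g\ne0\}$. Hence any such component that meets $Y$ lies in $Y$, and $\{g\ne0\}$ fills $Y$. Since $\deg g\le d+2$, the bounds \eqref{eq:first} and \eqref{eq:second}, with $d+2$ in place of $d$, apply to $\dist_{K_\eta}(p,q)$. By Proposition \ref{prp:cover}(\textit{i}), they apply to $\dist_K(p,q)$.

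Thus $p$ and $q$ lie in one component of $C\cap K$, for a curve $C$ of the stated degree. This component is semi-algebraic, so it contains a semi-algebraic path from $p$ to $q$.
\end{proof}

The proof of Theorem \ref{thm:algo} uses the following known facts.
\begin{enumerate}[label=(F\arabic*)]
\item \citep{SS2018} Let $N$ integer polynomials in $N$ variables, of degrees at most $d_i\ge1$, be given by a division-free straight-line program of length $\Lambda$. Let its constants and their coefficients have at most $\sigma$ bits. A rational univariate representation of the solutions with nonzero Jacobian can be computed, with error probability at most $2^{-k}$, in time polynomial in $N$, $\Lambda$, $\sigma$, $k$, and $\prod_id_i$. Its coefficients have $\sigma(N\prod_id_i)^{O(1)}$ bits.
\item \citep[Chapters 11 and 14]{BPR2006} Consider formulas in integer polynomials of degree at most $d\ge2$, with coefficients of $\sigma$ bits. For a fixed number of variables, cylindrical decomposition and quantifier elimination take polynomial time and produce coefficients of $\sigma d^{O(1)}$ bits. If a subset of $\R$ is defined by an existential formula in $N$ variables, its nonzero boundary points have absolute values between $2^{-\sigma d^{O(N)}}$ and $2^{\sigma d^{O(N)}}$.
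\item \citep[Liouville's inequality;][Chapter 1]{BG2006} A nonzero algebraic number of degree at most $\nu$ and logarithmic height at most $\lambda$ has absolute value between $\exp(-\nu\lambda)$ and $\exp(\nu\lambda)$.
\item \citep{Schwartz1980} A nonzero polynomial of degree $a$ vanishes at a uniform random point of a grid with $2^k$ values per coordinate with probability at most $a2^{-k}$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:algo}]
We first treat $S=\{g\ne0\}$, with $g=P$. Fix $\kappa$, and call a quantity \emph{polynomial} if it is $D^{O(1)}$. Random choices are made from grids with $2^k$ values per coordinate, where $k$ is a large constant multiple of $L\log D$. Steps 1--4 assume that these choices avoid certain hypersurfaces, and Step 5 bounds the probability that they do not.

\emph{Step 1: representation.} By Proposition \ref{prp:blocks}, every chart that occurs has polynomial $\delta$ and $e$. Its equations are stored as a straight-line program. Coordinates that have been fixed to rational values are kept as variables subject to linear equations, so all programs have integer constants. Forming a lift or a ridge requires first and second derivatives and division-free determinants \citep{Berkowitz1984}. This multiplies the length of the program by $n^{O(1)}$. At most $11\kappa\sqrt n+1$ such operations are nested, so all lengths and all intermediate degrees are polynomial.

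For a given call, let $\sigma\ge k$ bound the bit sizes of the coefficients and of the fixed coordinates, and the heights of the coordinates of the input point. The polynomials formed in the call then have coefficients of $\sigma D^{O(1)}$ bits. The points of a chart over a rational base point are computed by applying (F1) to $F=0$, $yg=1$. Each generates a number field of polynomial degree. We store a point through defining polynomials and isolating intervals for its coordinates. By (F3), the sign of any of our polynomials at such a point is decided by numerical evaluation.

\emph{Step 2: the curve.} Every irreducible component of $\overline\Gamma$ dominates the $t$-axis. A random linear form $z$ separates the points of a generic fiber. Then $(t,z)$ maps $\overline\Gamma$ birationally onto a plane curve $Q(t,z)=0$, with inverse $x_i=V_i(t,z)/\partial_zQ(t,z)$, where $Q$ and the $V_i$ have polynomial degree. After making $Q$ monic in $z$, the coefficients are rational functions of $t$ of polynomial degree. We recover them by rational interpolation from polynomially many fibers, computed by (F1) at random integers $t$. Clearing denominators gives coefficients of $\sigma D^{O(1)}$ bits.

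Let $\Theta$ consist of the real roots of the leading coefficient and of the discriminant of $Q$ in $z$. Its size is polynomial. Over each complementary interval, the real points of $\overline\Gamma$ are the graphs given by the ordered real roots of $Q$. They satisfy $F=0$ and \eqref{eq:lift}, so they lie in $X$ and have $t=h>0$. Such a graph therefore ends on the left at a value of $\Theta$. It has a limit in $X$ there, because it is semi-algebraic and $h$ has compact sublevel sets.

Each coordinate of this limit is defined by a formula with a fixed number of variables. By (F2), it is computed in time $(\sigma D)^{O(1)}$ and has height $\sigma D^{O(1)}$. The limit lies in the finite fiber of $\overline\Gamma$ over an element of $\Theta$, so it generates a field of polynomial degree.

\emph{Step 3: the local move.} Let $p\in X$ generate a field of polynomial degree and have height $\sigma D^{O(1)}$. In this step, $\beta$ denotes numbers of the form $\sigma D^{O(1)}$, which may increase from one occurrence to the next.

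By (F3), $\|p\|\le2^\beta$ and $|g(p)|,|\Delta(p)|\ge2^{-\beta}$. Likewise, the gradient and the Hessian determinant of $h$ at $p$, in base coordinates, are each zero or at least $2^{-\beta}$ in norm. The implicit function theorem, with these bounds, represents $X$ near $p$ as a single graph over a base ball of radius $2^{-\beta}$. On this ball, the derivatives of the graph and of $h$ up to order three are at most $2^\beta$.

If $p$ is not critical, let $\xi$ approximate the direction of steepest descent. If $p$ is a nondegenerate critical point other than a minimum, let $\pm\xi$ approximate a unit eigenvector of the least Hessian eigenvalue, which is at most $-2^{-\beta}$. Taylor's formula gives a cube of side $2^{-\beta}$, in the chosen direction from the base point of $p$, with the following property. Along the lift of the segment to any point of the cube, $h<h(p)$ except at $p$. Choose a random dyadic point of the cube, and let $p'$ be the end of the lift. It is found by (F1) and recognized by its proximity to $p$.

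The derivative $\partial_mh$ cannot vanish identically on a component of $X$. Otherwise a line parallel to the $x_m$-axis would lift entirely into a compact level set of $h$. By analyticity and the B\'ezout inequality, the base points of the real zeros of $\partial_mh$ lie on a hypersurface of polynomial degree. So we may assume that $p'\in X^*$.

Now apply the same graph representation to $X^*$ at $p'$. Choose a random dyadic base point in a cube of side $2^{-\beta}$, small enough that $t<h(p)$ on it, and lift the segment to that point. This carries out step (\textit{ii})(a) in time $(\sigma D)^{O(1)}$, with base coordinates of $\sigma D^{O(1)}$ bits.

\emph{Step 4: correctness and cost of Algorithm \ref{alg}.} We may assume that the base point just chosen has $t\notin\Theta$ and is not a zero of any $H_i(\cdot,u^{(i)})$. We argue by descending induction on the depth; calls with $m=1$ make no recursive calls. The $i$th recursive call returns a critical point in the same component of the fiber of $X_i$. By Proposition \ref{prp:generic}, this point lies on $X_{i+1}$, and its base coordinates as a point of $X_{i+1}$ have not changed. Hence step (\textit{ii})(b) reaches $\Gamma$ along a path on which $h=t$ is constant. Step (\textit{ii})(c) lowers $h$ to a value in $\Theta$.

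These values strictly decrease from one iteration to the next. The loop therefore stops after at most $|\Theta|$ iterations, at a critical point joined to the input within its sublevel set. In particular, each call makes polynomially many recursive calls.

Bit sizes do not accumulate within a call. Each iteration starts at the input or at a limit point from Step 2, whose height is bounded in terms of $\Gamma$ alone. All the points in step (\textit{ii})(b) lie over initial segments of one rational base point. Thus $\sigma$ is multiplied by $D^{O(1)}$ only when the depth increases. There are $D^{O(L)}$ calls, each with $\sigma\le\tau D^{O(L)}$, and the total cost is $\tau^{O(1)}D^{O(L)}$.

\emph{Step 5: error probability.} There are $D^{O(L)}$ random choices and uses of (F1). Conditionally on the past, each random choice must avoid a hypersurface of polynomial degree. For the centers and the base points, this follows from Proposition \ref{prp:generic} and $(5e_{l+1})^{m_l}\le D$. For $z$ and the interpolation nodes, it follows from the B\'ezout inequality. By (F1) and (F4), the total error probability is $D^{O(L)}2^{-k}\le1/3$. A run that exceeds the time bound is stopped.

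\emph{Step 6: components.} By Proposition \ref{prp:generic} with $j=n$, a random $u$ makes $h$ a Morse function on $S$. It has at most $(5d)^n$ critical points, which are computed by (F1). Form the graph described after Algorithm \ref{alg}, using the first move in Step 3. The polynomially many runs do not affect the form of the bounds in Steps 4 and 5.

We claim that, for every $a$, the components of the subgraph on the critical points with $h\le a$ correspond bijectively to those of $\{h\le a\}$. Passing a critical value attaches one cell for each critical point at that level, of dimension equal to its index \citep{Milnor1963}. A cell of dimension zero creates a component. A cell of dimension one joins the components of the strict sublevel set that contain its two descending sides. A cell of higher dimension is attached to the single component that contains its descending directions. In the last two cases, Algorithm \ref{alg} returns critical points in exactly these components. The claim follows by induction on the critical values, and for large $a$ it gives the components of $S$.

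For a query point that is not critical, the first move in Step 3 costs $(\tau D)^{O(1)}$ and yields a rational point of the same component, with $(\tau D)^{O(1)}$ bits. One run of Algorithm \ref{alg} then identifies that component.

\emph{Step 7: algebraic sets.} Let $S=\{P=0\}$ be bounded. By (F2), we can choose an integer $R$ and a rational $\eta>0$, each of $\tau d^{O(n)}$ bits, as follows. The open ball of radius $R$ contains $S$. The number $\eta$ is smaller than the minimum of $P^2$ on the boundary sphere and than every positive critical value of $P^2$.

Put $O=\{P^2<\eta,\ \|x\|<R\}$. The map $P^2:O\setminus S\to(0,\eta)$ is a proper submersion. Hence the components of $O$ correspond to those of $O\cap\{P^2\le\eta'\}$ for every $\eta'\in(0,\eta)$, and therefore to those of $S$. They are the components of $\{(\eta-P^2)(R^2-\|x\|^2)\ne0\}$ on which both factors are positive. The case already treated applies, with degree $2d+2$.

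Finally, $D^{O(L)}=B(n,d)^{O(1)}$ for the best integer $\kappa\in[2,n]$.
\end{proof}

\end{document}
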